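\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{mth}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Lap}{\Delta}
\newcommand{\eqpot}{\check Q}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\bfk}{\mathbf k}
\newcommand{\bfK}{\mathbf K}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\erfc}{\operatorname{erfc}}

\begin{document}

\title[Boundary universality]{A short proof of boundary universality\\ in the random normal matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 60B20. Secondary: 60G55; 30H20; 32W05}
\keywords{Random normal matrix; Universality; Obstacle function; $\dbar$-estimate.}

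\begin{abstract}
We give a short proof that the eigenvalues of a random normal matrix, rescaled about any regular boundary point of the droplet, converge to the boundary Ginibre point field. No symmetry of the potential and no condition on the rest of the boundary is needed. The proof uses the maximum principle, the Bargmann transform and one application of H\"ormander's estimate.
\end{abstract}

\maketitle

The eigenvalues of a random normal matrix of order $n$ in a potential $Q$ form a system $\{\zeta_j\}_1^n\subset\C$ whose joint density is proportional to
\[
\prod_{j<k}|\zeta_j-\zeta_k|^2\,\prod_{j=1}^n e^{-nQ(\zeta_j)}.
\]
For large $n$ the system fills out a compact set $S$, the droplet. Near a point of $\partial S$, on the scale $n^{-1/2}$, one expects to see the determinantal point field with kernel
\begin{equation}\label{bg}
K(z,w)=G(z,w)F(z+\bar w),
\end{equation}
where $G(z,w)=e^{z\bar w-|z|^2/2-|w|^2/2}$ and $F(z)=\frac12\erfc(z/\sqrt2)$. For the Ginibre potential $Q=|\zeta|^2$ this is due to Forrester and Honner \cite{FH}; see also \cite{BS}.

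Ameur, Kang and Makarov \cite{AKM} obtained \eqref{bg} from Ward's equation when the limit is known to be translation invariant, and in particular for radially symmetric potentials with connected droplet. They conjectured that it holds at all regular boundary points. Hedenmalm and Wennman \cite{HW} proved this when $\partial S$ is a regular Jordan curve, through an asymptotic expansion of the orthogonal polynomials; see \cite{He} for another route to that expansion.

The simplest proof we know of is that of Cronvall and Wennman \cite{CW}, which allows $\partial S$ to consist of several analytic curves. They bound the limiting kernel from above by a short Paley--Wiener argument. For the lower bound they note that the usual localization by $\dbar$-estimates breaks down at the boundary. Instead they construct wave functions which peak along curves close to $\partial S$, with zeros obtained by discretizing an auxiliary measure. They then sum these to a trial kernel and estimate the cancellation in the sum.

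We show that this construction can be dispensed with. The obstacle to localization is that $K(\cdot,w)$ decays only like $1/|z|$ along the boundary, because its Fourier transform in that direction has a jump. But there is no need to localize the kernel itself. It is enough to test against functions whose Fourier transform is smooth and supported on the correct side of the jump. These decay faster than any power, so cutting them off produces an error smaller than any power of $n$. One can then afford a $\dbar$-estimate which loses a power of $n$, and such an estimate holds for every subharmonic weight, whatever the shape of the droplet.

\subsection*{Notational conventions}
We put $\Lap=\partial\dbar$ and $dA=dx\,dy/\pi$, and $L^2$ means $L^2(\C,dA)$. Throughout, $z=x+iy$ and $x_\pm=\max(\pm x,0)$. The standard Gaussian density is $\gamma(t)=(2\pi)^{-1/2}e^{-t^2/2}$. A \textit{cocycle} is a function $g(z)\overline{g(w)}$ with $g$ continuous and unimodular. The letter $C$ stands for constants independent of $n$, and $n$ is always taken sufficiently large.

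\section{Introduction and results}

\subsection{The droplet and the obstacle function}
Our assumptions are those of \cite{AKM}. The potential $Q:\C\to\R\cup\{+\infty\}$ is lower semicontinuous, finite on a set of positive capacity, and satisfies
\begin{equation}\label{growth}
\liminf_{\zeta\to\infty}\frac{Q(\zeta)}{\log|\zeta|}>2.
\end{equation}
The \textit{equilibrium measure} $\sigma$ is the probability measure which minimizes
\[
\iint\log\frac1{|\zeta-\eta|}\,d\sigma(\zeta)\,d\sigma(\eta)+\int Q\,d\sigma,
\]
and the \textit{droplet} $S$ is its support, a compact set. We assume that $Q$ is real analytic with $\Lap Q>0$ in a neighbourhood of $S$.

We use two classical facts; see \cite{ST,HM}. First, $d\sigma=\mathbf 1_S\,\Lap Q\,dA$. Second, for a suitable constant $c$, the \textit{obstacle function}
\[
\eqpot(\zeta)=c+\int\log|\zeta-\eta|^2\,d\sigma(\eta)
\]
satisfies Frostman's conditions
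\begin{equation}\label{frost}
\eqpot=Q\quad\text{on }S,\qquad \eqpot\le Q\quad\text{a.e. on }\C.
\end{equation}
As the potential of a bounded density, $\eqpot$ is $C^1$-smooth. It is subharmonic in $\C$, harmonic off $S$, and
\begin{equation}\label{inf}
\eqpot(\zeta)=\log|\zeta|^2+O(1),\qquad \zeta\to\infty.
\end{equation}

A point $p\in\partial S$ is \textit{regular} if, near $p$, the boundary is a simple real analytic arc with $S$ on one side and its complement on the other.

\subsection{The rescaled process}
Let $\bfk_n$ be the reproducing kernel for the polynomials of degree less than $n$ in $L^2(e^{-nQ}dA)$. The system $\{\zeta_j\}_1^n$ is determinantal with respect to $dA$, with kernel
\[
\bfK_n(\zeta,\eta)=\bfk_n(\zeta,\eta)\,e^{-nQ(\zeta)/2-nQ(\eta)/2}.
\]
Given $p\in S$ and $\theta\in\R$, put $z_j=e^{-i\theta}\sqrt{n\Lap Q(p)}\,(\zeta_j-p)$. The process $\Theta_n=\{z_j\}_1^n$ has the kernel
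\[
K_n(z,w)=\frac1{n\Lap Q(p)}\,\bfK_n\Big(p+\frac{e^{i\theta}z}{\sqrt{n\Lap Q(p)}},\;p+\frac{e^{i\theta}w}{\sqrt{n\Lap Q(p)}}\Big).
\]
Its $k$-point intensities $\det(K_n(z_i,z_j))_{i,j=1}^k$ are unchanged when $K_n$ is multiplied by a cocycle. As in \cite{AKM}, convergence of processes means locally uniform convergence of all intensities.

\subsection{Universality at regular boundary points}

\begin{mth}\label{main}
Let $p$ be a regular boundary point and let $e^{i\theta}$ be the outer normal to $S$ at $p$. There are cocycles $c_n$ such that
\[
c_n(z,w)K_n(z,w)\to G(z,w)F(z+\bar w)
\]
locally uniformly on $\C^2$. In particular, $\Theta_n$ converges to the boundary Ginibre point field, the unique point field with correlation kernel \eqref{bg}.
\end{mth}

If $Q$ is radially symmetric and $S$ is connected, then $S$ is a disc or an annulus and every boundary point is regular. Thus Theorem \ref{main} contains the universality theorem \cite[Theorem 6]{AKM}, as well as its version for translation invariant limits. It also contains the soft edge theorem of \cite{CW}, where it is assumed in addition that the whole boundary is regular and that $Q>\eqpot$ off $S$.

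The limiting one-point function is $R(z)=F(2x)$. Since $F(t)+F(-t)=1$, we have
\[
|R(z)-\mathbf 1_{\{x<0\}}|=F(2|x|)\le e^{-2x^2},\qquad
\int_\R x\big(R(x)-\mathbf 1_{\{x<0\}}\big)\,dx=\frac12\int_0^\infty tF(t)\,dt=\frac18 .
\]
So the a priori estimates and the $1/8$-formula \cite[Theorems 3 and 4]{AKM} follow, at every regular point.

Several ingredients of the proof are borrowed. The expansions and the pointwise bound in Section \ref{weights} are standard and appear in \cite{AKM}; we include their proofs. Cutting off a model function and correcting it by a $\dbar$-estimate is the peak section method \cite{T}. The obstacle function was used as a weight for this purpose, in the interior of the droplet, in \cite{Be,AHM,AKM}. The description of \eqref{bg} by the Bargmann transform is from \cite{HH}, and Step 2 in Section \ref{ident} is the Paley--Wiener argument of \cite{CW}. What is new, as far as we know, is Lemma \ref{approx} and its use with smooth test functions in Step 3.

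\subsection{Organization of the paper}
In Section \ref{weights} we rescale $Q$ and $\eqpot$. Section \ref{appr} contains the approximation lemma, and Section \ref{ident} completes the proof of Theorem \ref{main}. Section \ref{concl} is not needed for that proof. There we comment on the hypotheses and give a brief derivation of the general results of \cite{AKM} on compactness and Ward's equation.

\section{Rescaled weights}\label{weights}

\subsection{Expansions at the boundary}
Replacing $Q(\zeta)$ by $Q(p+e^{i\theta}\zeta/\sqrt{\Lap Q(p)})$ affects neither the hypotheses nor $K_n$. We may therefore assume that
\[
p=0,\qquad\theta=0,\qquad\Lap Q(0)=1.
\]
From now on $\zeta=z/\sqrt n$ and $\eta=w/\sqrt n$. Define the holomorphic polynomial
\[
h(\zeta)=\tfrac12Q(0)+\partial Q(0)\,\zeta+\tfrac12\big(\partial^2Q(0)-1\big)\zeta^2 .
\]

\begin{lem}\label{taylor}
With $\xi=\re\zeta$ we have, as $\zeta\to0$,
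\[
Q-2\re h=2\xi^2+O(|\zeta|^3),\qquad \eqpot-2\re h=2\xi_-^2+O(|\zeta|^3).
\]
\end{lem}

\begin{proof}
The first expansion is Taylor's formula, since $|\zeta|^2+\re\zeta^2=2\xi^2$.

Let $\Gamma$ be the boundary arc through $0$. The function $\eqpot$ is harmonic outside $S$ and has the real analytic boundary values $Q$ on $\Gamma$. By the reflection principle, it agrees outside $S$, near $0$, with a function $V$ harmonic in a full neighbourhood of $0$. Put $M=Q-V$. Since $Q-\eqpot$ is $C^1$ near $0$ and vanishes on $S$, both $M$ and $\nabla M$ vanish on $\Gamma$. The Hessian of $M$ at $0$ therefore annihilates the tangent to $\Gamma$, which is the imaginary axis. Its trace is $4\Lap Q(0)=4$. Hence $M=2\xi^2+O(|\zeta|^3)$.

Now $Q-\eqpot=M\,\mathbf 1_{\C\setminus S}$ near $0$, and the sets $\C\setminus S$ and $\{\xi>0\}$ differ only where $\xi=O(|\zeta|^2)$. Thus $Q-\eqpot=2\xi_+^2+O(|\zeta|^3)$, which gives the second expansion.
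\end{proof}

We introduce the weights
\[
\phi_n(z)=n(Q-2\re h)(\zeta),\qquad \psi_n(z)=n(\eqpot-2\re h)(\zeta).
\]
Note that $\psi_n$ is subharmonic in the whole plane. With $r_n=n^{1/8}$, Lemma \ref{taylor} gives
\begin{equation}\label{loc}
\phi_n(z)=2x^2+O(n^{-1/8}),\qquad\psi_n(z)=2x_-^2+O(n^{-1/8}),\qquad |z|\le2r_n .
\end{equation}

\subsection{A pointwise bound}
Let $\calH_n$ be the space of entire functions $f(z)=q(\zeta)e^{-nh(\zeta)}$, where $q$ is a polynomial of degree less than $n$, normed by
\[
\|f\|_n^2=\int|f|^2e^{-\phi_n}\,dA=n\int|q|^2e^{-nQ}\,dA .
\]
Its reproducing kernel is $L_n(z,w)=n^{-1}\bfk_n(\zeta,\eta)\,e^{-nh(\zeta)-n\overline{h(\eta)}}$, so that
\begin{equation}\label{KL}
K_n(z,w)=e^{in\im(h(\zeta)-h(\eta))}\,L_n(z,w)\,e^{-\phi_n(z)/2-\phi_n(w)/2}.
\end{equation}

\begin{lem}\label{bound}
For $f\in\calH_n$ and $z\in\C$ we have $|f(z)|^2\le C\|f\|_n^2\,e^{\psi_n(z)}$. In particular, $L_n(z,z)\le Ce^{\psi_n(z)}$.
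\end{lem}

\begin{proof}
Choose $b$ with $\Lap Q\le b$ in a neighbourhood of $S$, and let $\zeta_0\in S$. The function $|q|^2e^{-nQ+nb|\zeta-\zeta_0|^2}$ has a subharmonic logarithm in the disc $|\zeta-\zeta_0|<n^{-1/2}$, whose measure is $1/n$. By the mean value inequality and \eqref{frost},
\[
|q|^2e^{-n\eqpot}\le e^b\|f\|_n^2\qquad\text{on }S.
\]
The function $\log|q|^2-n\eqpot$ is subharmonic off $S$, and tends to $-\infty$ at infinity by \eqref{inf}. By the maximum principle, the inequality holds on all of $\C$. Its left side equals $|f(z)|^2e^{-\psi_n(z)}$. For the last assertion take $f=L_n(\cdot,z)$.
\end{proof}

\section{Approximation by weighted polynomials}\label{appr}

We use H\"ormander's estimate in the following form \cite[Theorem 4.2.6, with $a=1$]{H}. If $\psi$ is a continuous subharmonic function on $\C$ and $u\in C_0^\infty(\C)$, then $\dbar v=u$ has a solution with
\begin{equation}\label{horm}
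\int\frac{|v|^2e^{-\psi}}{1+|z|^2}\,dA\le\int|u|^2(1+|z|^2)\,e^{-\psi}\,dA .
\end{equation}
This is the usual estimate for the weight $\psi+\log(1+|z|^2)$, whose Laplacian is at least $(1+|z|^2)^{-2}$. No strict subharmonicity of $\psi$ is required.

\begin{lem}\label{approx}
Let $f$ be an entire function such that
\begin{equation}\label{decay}
|f(z)|\le C(1+|z|)^{-6}\,e^{x_-^2},\qquad z\in\C.
\end{equation}
Then there are $f_n\in\calH_n$ such that $f_ne^{-\phi_n/2}\to fe^{-x^2}$ in $L^2$ and $f_n\to f$ locally uniformly.
\end{lem}

\begin{proof}
Fix $\chi\in C_0^\infty(\C)$ with $\chi=1$ for $|z|\le1$ and $\chi=0$ for $|z|\ge2$, and put $\chi_n(z)=\chi(z/r_n)$. The function $u_n=f\,\dbar\chi_n$ is supported in the annulus $r_n\le|z|\le2r_n$. There we have $|\dbar\chi_n|^2(1+|z|^2)\le C$ and, by \eqref{loc} and \eqref{decay}, $|f|^2e^{-\psi_n}\le Cr_n^{-12}$. So \eqref{horm} provides a solution of $\dbar v_n=u_n$ with
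\begin{equation}\label{vn}
\int\frac{|v_n|^2e^{-\psi_n}}{1+|z|^2}\,dA\le Cr_n^{-10}=Cn^{-5/4}.
\end{equation}

The function $f_n=\chi_nf-v_n$ is entire. Write it as $q(\zeta)e^{-nh(\zeta)}$ with $q$ entire. By \eqref{vn} and \eqref{inf},
\[
\int|q(\zeta)|^2(1+|\zeta|)^{-2n-2}\,dA(\zeta)<\infty.
\]
Hence $q$ is a polynomial of degree less than $n$, and $f_n\in\calH_n$.

By \eqref{growth} and \eqref{inf} there is $\varepsilon>0$ such that $Q-\eqpot\ge\varepsilon\log|\zeta|$ for large $|\zeta|$. Also, $Q-\eqpot\ge0$ almost everywhere. For $n\ge2/\varepsilon$ it follows that
\[
e^{\psi_n(z)-\phi_n(z)}=e^{-n(Q-\eqpot)(\zeta)}\le\frac C{1+|\zeta|^2}\le\frac{Cn}{1+|z|^2}\qquad\text{a.e.}
\]
Thus \eqref{vn} gives $\int|v_n|^2e^{-\phi_n}\,dA\le Cn^{-1/4}$. On the other hand, $\chi_nfe^{-\phi_n/2}\to fe^{-x^2}$ in $L^2$, by \eqref{loc} and dominated convergence. This proves the first assertion. By \eqref{loc}, the entire functions $f_n-f$ then tend to $0$ in $L^2_{\mathrm{loc}}$, and hence locally uniformly.
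\end{proof}

\section{Identification of the limit}\label{ident}

\subsection{The Bargmann transform}
Let $\calF$ be the Hilbert space of entire functions with $\|f\|^2=\int|f|^2e^{-2x^2}dA<\infty$. Bargmann's theorem \cite{Ba} says that
\[
\calB g(z)=\int_\R g(t)\,e^{tz}\gamma(t)\,dt
\]
defines a unitary map of $L^2(\R,\gamma\,dt)$ onto $\calF$. Indeed, $\calB$ takes the Hermite polynomials $(-1)^j\gamma^{(j)}/\gamma$ to the functions $z^je^{z^2/2}$, and both families are orthogonal bases with squared norms $j!$. Put
\begin{equation}\label{L}
L(z,w)=\int_{-\infty}^0e^{t(z+\bar w)}\gamma(t)\,dt=e^{(z+\bar w)^2/2}F(z+\bar w).
\end{equation}

\subsection{Proof of Theorem \ref{main}}
We show that $L_n\to L$ locally uniformly on $\C^2$. Let $w_n\to w$ and put $k_n=L_n(\cdot,w_n)$. It suffices to prove that every subsequence of $(k_n)$ has a further subsequence converging locally uniformly to $L(\cdot,w)$.

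\smallskip
\textit{Step 1: Compactness.} By Lemma \ref{bound} and \eqref{loc} we have $\|k_n\|_n^2=L_n(w_n,w_n)\le C$, and therefore $|k_n|^2\le Ce^{\psi_n}$. By Montel's theorem we can pass to a subsequence along which $k_n\to k$ locally uniformly. The limit is entire and $|k(z)|\le Ce^{x_-^2}$.

The functions $k_ne^{-\phi_n/2}$ are bounded in $L^2$ and converge locally uniformly to $ke^{-x^2}$. Hence $k\in\calF$, and the convergence also holds weakly in $L^2$. Write $k=\calB g$. We determine $g$ separately on the two half-lines.

\smallskip
\textit{Step 2: $g=0$ on $(0,\infty)$.} Let $a\in C_0^\infty(0,\infty)$ and $\tilde a(z)=\int a(t)e^{-tz}\,dt$. Two integrations by parts give $|\tilde a(z)|\le C|z|^{-2}$ for $x>0$. By Fubini's theorem and Fourier inversion,
\[
\int_\R a\,g\,\gamma\,dt=\frac1{2\pi}\int_\R k(x+iy)\,\tilde a(x+iy)\,dy,\qquad x>0 .
\]
Since $k$ is bounded in the right half-plane, the right side is $O(1/x)$. Letting $x\to+\infty$ we get $\int ag\gamma\,dt=0$. As $a$ was arbitrary, $g=0$ a.e. on $(0,\infty)$.

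\smallskip
\textit{Step 3: $g(t)=e^{t\bar w}$ on $(-\infty,0)$.} Let $a\in C_0^\infty(-\infty,0)$ be supported in $[-T,0]$, and put $f=\calB a$. Six integrations by parts give $|f(z)|\le C(1+|z|)^{-6}e^{Tx_-}$. Since $Tx_-\le x_-^2+T^2/4$, condition \eqref{decay} holds. Take $f_n$ from Lemma \ref{approx}. The reproducing property reads
\[
f_n(w_n)=\int f_ne^{-\phi_n/2}\cdot\overline{k_ne^{-\phi_n/2}}\,dA .
\]
In the integral, the first factor converges strongly in $L^2$ and the second weakly. In the limit we obtain $f(w)=\langle f,k\rangle_\calF$, that is,
\[
\int_\R a(t)\,e^{tw}\gamma(t)\,dt=\int_\R a(t)\,\overline{g(t)}\,\gamma(t)\,dt .
\]
As $a$ was arbitrary, $g(t)=e^{t\bar w}$ a.e. on $(-\infty,0)$.

\smallskip
Steps 2 and 3 show that $k=L(\cdot,w)$, and so $L_n\to L$. Now put
\[
c_n(z,w)=g_n(z)\overline{g_n(w)},\qquad g_n(z)=e^{-in\im h(\zeta)-ixy}.
\]
Since $z^2/2-x^2=-|z|^2/2+ixy$, it follows from \eqref{KL}, \eqref{loc} and \eqref{L} that $c_nK_n$ converges locally uniformly to $K(z,w)=G(z,w)F(z+\bar w)$. The intensities then converge as well.

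Finally, by \eqref{L}, $L$ is the reproducing kernel of the closed subspace $\{\calB g:\ g=0\text{ on }(0,\infty)\}$ of $\calF$. Hence $K$ is the continuous kernel of an orthogonal projection in $L^2$. A locally trace class operator $T$ with $0\le T\le1$ defines a unique determinantal point field \cite[Theorem 3]{So}, and this completes the proof. \qed

\section{Concluding remarks}\label{concl}

\subsection{The hypotheses}
Real analyticity entered only through Lemma \ref{taylor}. Suppose merely that $Q$ is $C^2$-smooth near $S$, that $\Lap Q(p)>0$, and that the two expansions in that lemma hold with error $O(|\zeta|^{2+\alpha})$ for some $\alpha>0$. Then Theorem \ref{main} remains true. One takes $r_n=n^\delta$ with $0<\delta(2+\alpha)<\alpha/2$, and replaces the exponent $6$ in \eqref{decay} by an integer $N$ with $\delta(2N-2)>1$.

We have not considered hard edges, which are also treated in \cite{CW}. Nor do we reprove the classification in \cite{AKM} of translation invariant solutions to the Ward and mass-one equations, since our argument bypasses it.

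\subsection{Arbitrary points and Ward's equation}
The following statement combines Theorems 1 and 2 of \cite{AKM}. It concerns any point of the droplet, possibly varying with $n$, and it too has a short proof in the present notation. The use of a difference quotient below is a familiar device; see \cite{HW2} for a related treatment of Ward's identity.

\begin{thm}
Rescale about points $p_n\in S$ with arbitrary angles $\theta_n$. There are cocycles $c_n$ such that every subsequence of $(c_nK_n)$ has a locally uniformly convergent subsequence. Each limit $K$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $K=G\Psi$, where $\Psi$ is Hermitian and entire in $z$ and $\bar w$.
\item $\int|K(z,w)|^2\,dA(w)\le K(z,z)$, and the kernel $G-K$ is positive semidefinite.
\item The function $R(z)=K(z,z)$ vanishes identically or nowhere. In the second case the function
\[
\calC(z)=\frac1{R(z)}\int\frac{|K(z,w)|^2}{z-w}\,dA(w)
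\]
is smooth and satisfies Ward's equation $\dbar\calC=R-1-\Lap\log R$.
\end{enumerate}
\end{thm}

\begin{proof}
Normalize as in Section \ref{weights}, separately for each $n$. Since $S$ is compact and $\Lap Q>0$ there, Taylor's formula gives $\phi_n\to2x^2$ locally uniformly, and Lemma \ref{bound} holds with a uniform constant. By \eqref{frost}, $R_n(z):=K_n(z,z)\le C$ almost everywhere, and the kernels $L_n$ are locally uniformly bounded. Pass to a subsequence along which $L_n$ converges locally uniformly, and now let $L$ denote its limit. With the cocycles of Section \ref{ident} we get (i), with $\Psi=L/L_0$. Here $L_0(z,w)=e^{(z+\bar w)^2/2}$ is the reproducing kernel of $\calF$.

For finite sums $f=\sum\alpha_jL(\cdot,z_j)$ and $f_0=\sum\alpha_jL_0(\cdot,z_j)$, Fatou's lemma gives
\[
\|f\|^2\le s:=\sum_{j,k}\alpha_j\bar\alpha_kL(z_k,z_j).
\]
The case of a single term is the inequality in (ii). Moreover $s=\langle f,f_0\rangle_\calF\le\sqrt s\,\|f_0\|$, so $s\le\|f_0\|^2$. This says that $L_0-L$ is positive semidefinite, and hence so is $G-K$.

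For (iii), put $B_n(z,w)=|K_n(z,w)|^2/R_n(z)$. This is a probability density in $w$, bounded by $R_n(w)$. Hence the functions $\calC_n(z)=\int B_n(z,w)(z-w)^{-1}dA(w)$ are uniformly bounded on each compact set. Let $\ell_n(z,w)=n^{-1}\bfk_n(\zeta,\eta)$, which reproduces polynomials of degree less than $n$ for the measure $d\mu_n(w)=e^{-nQ(\eta)}dA(w)$. Fix $z$, write $k=\ell_n(\cdot,z)$, and apply the reproducing property at $z$ to the polynomial $(k(w)-k(z))/(w-z)$. After division by $k(z)>0$ this gives
\[
\partial\log\ell_n(z,z)=-\calC_n(z)+\int\frac{\ell_n(z,w)}{z-w}\,d\mu_n(w).
\]
We apply $\dbar$. Since $\log\ell_n(z,z)-\log L_n(z,z)$ is harmonic, the result is
\begin{equation}\label{ward}
\Lap\log L_n(z,z)=R_n(z)-\dbar\calC_n(z)
\end{equation}
in the sense of distributions. On any disc $D$, the function $\log L_n(z,z)$ is therefore the sum of the uniformly bounded function
\[
\re\int_D\Big(R_n(w)\log|z-w|^2-\frac{\calC_n(w)}{\bar z-\bar w}\Big)\,dA(w)
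\]
and a harmonic function, which is uniformly bounded above. If $R$ has a zero in $D$, Harnack's inequality forces these harmonic functions to tend to $-\infty$ throughout $D$. As $D$ is arbitrary, $R$ then vanishes identically.

If $R>0$, then $B_n$ converges locally uniformly, and the region $|z-w|>\rho$ contributes at most $1/\rho$ to $\calC_n(z)$ and to $\calC(z)$. Hence $\calC_n\to\calC$ locally uniformly. Since $\log L(z,z)=\log R(z)+2x^2$, the limit of \eqref{ward} is Ward's equation. Its right side is smooth, so $\calC$ is smooth by Weyl's lemma.
\end{proof}

\end{document}
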